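\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\MM}{\mathcal M}
\newcommand{\PP}{\mathbb P_\delta}
\newcommand{\bG}{\mathbf G}
\newcommand{\bC}{\mathbf C}
\newcommand{\be}{\mathbf e}
\newcommand{\bj}{\mathbf j}
\newcommand{\bn}{\mathbf n}
\newcommand{\eK}{\mathsf K}
\newcommand{\eE}{\mathsf E}
\newcommand{\para}[1]{\par\medskip\noindent\textbf{#1}}
\newcommand{\step}[1]{\par\smallskip\noindent\textsl{#1}}

\title{On orbit flips and almost-collisions\\ in the hierarchical three-body problem.}
\author{Claude}
\date{Autonomous unpublished manuscript}

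\begin{document}
\maketitle

\begin{abstract}
We consider the Newtonian three-body problem in space, with arbitrary masses, when a binary is orbited by a distant body on an eccentric ellipse. Simulations and formal averaging predict that the binary can reverse its sense of revolution while its eccentricity approaches $1$; this is the eccentric Kozai--Lidov effect. We prove that the effect occurs for the exact equations, and that it recurs forever. Let $\alpha$ be the ratio of the semi-major axes. In a strip of initial data of probability $O(\sqrt\alpha)$, an explicit pendulum decides the fate of all solutions outside a set of probability $o(\sqrt\alpha)$. Either the binary flips infinitely often and its members come arbitrarily close without colliding, or it never flips and they stay apart. It follows that bounded almost-collision motions have probability at least of order $\sqrt\alpha$ when the two inner masses differ. We also find the exact asymptotic probability of a flip on the natural time scale of the effect.
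\end{abstract}

\noindent\textbf{Keywords:} Three-body problem, averaging, regularization, KAM tori.

\noindent\textbf{AMS Subject classification:} 70F07, 70F16, 70H08, 70K65.

\section{Introduction.}
A hierarchical triple consists of a binary and a third body that revolves around it at a large distance. The small parameter is the ratio $\alpha=a_1/a_2$ of the two semi-major axes. After averaging over both revolutions, the leading (quadrupole) part of the interaction is integrable. It produces the periodic exchange of eccentricity and inclination studied by Lidov and Kozai \cite{Lid,Koz}.

The next (octupole) term is smaller by a factor $\alpha$, but it changes the picture if the outer orbit is eccentric. In numerical experiments the binary passes from prograde to retrograde motion and back, through eccentricities extremely close to $1$ \cite{Nao,LN}; this can happen even from almost coplanar configurations \cite{Li}. This \emph{eccentric Kozai--Lidov effect} has become a standard explanation for retrograde planets and for mergers of stars and compact objects; see the review \cite{Rev}.

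The existing theory of the effect is formal. For a massless particle, Katz, Dong and Malhotra \cite{KDM} averaged the truncated secular equations once more, over the Kozai--Lidov cycles, and obtained a flip criterion. Sidorenko \cite{Sid} interpreted the effect as a resonance, and Klein and Katz \cite{KK} reduced it to a pendulum. The truncated equations with three positive masses are analysed in \cite{LH}. These works do not estimate the neglected terms. The difficulty is that a flip takes about $\alpha^{-7/2}$ inner revolutions, and leads the system towards the collision singularity. To our knowledge, the effect has not been proved for Newton's equations.

The closest rigorous results concern \emph{almost-collision motions}. These are bounded solutions without collisions along which the distance of two bodies has lower limit zero. Marchal \cite{Mar} predicted that they have positive measure. This was proved by Chenciner and Llibre \cite{CL} in the planar restricted problem, by F\'ejoz \cite{Fej} in the planar problem, and by Zhao \cite{Zha} in space. Zhao works near coplanar configurations and averages the octupole term away; his theorem asserts that the measure is positive, without estimating it. For four bodies, Clarke, Fejoz and Guardia \cite{CFG} constructed flipping orbits by a different mechanism, Arnold diffusion.

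In this paper we prove the eccentric Kozai--Lidov effect for the full three-body problem. We obtain a flip criterion valid for infinite time, the asymptotic probability of a flip, and an explicit lower bound on the probability of almost-collision.

\para{1A. The problem in precise terms.}
We fix masses $m_0,m_1,m_2>0$, in units where the gravitational constant and $m_0+m_1$ equal $1$, and put
\[
\kappa:=\frac{m_0m_1\sqrt{1+m_2}}{m_2},\qquad \beta:=\frac{m_2}{m_0m_1},\qquad \sigma:=m_0-m_1 .
\]
The center of mass is at rest. The Jacobi vectors are $r_1=q_1-q_0$ and $r_2=q_2-m_0q_0-m_1q_1$, and all energies and momenta are divided by $m_0m_1$. The inner and outer angular momenta are $\bG_1=r_1\times\dot r_1$ and $\bG_2$; their sum $\bC$ is conserved. We write $\bn:=\bG_2/|\bG_2|$, and $\be_1$ for the inner eccentricity vector. The \emph{outer frame} has its first axis towards the pericenter of the osculating outer ellipse, and its third axis along $\bn$.

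The mutual inclination $\iota\in[0,\pi]$ is the angle between $\bG_1$ and $\bG_2$. A solution \emph{flips} during a time interval if $\iota$ takes there both a value below $\pi/4$ and a value above $3\pi/4$.

Let $Q$ be a compact box with nonempty interior in $\{(L,\Lambda,c): L>0,\ 0<c<\Lambda\}$. For small $\de>0$, we consider all states whose two osculating orbits are ellipses with
\[
(\sqrt{a_1},\Lambda,c)\in Q,\qquad \Lambda:=\de\sqrt{a_2},\qquad c:=\kappa\de|\bC| .
\]
Let $\PP$ be the normalized Liouville measure on this set. Here $\de$ is of order $\sqrt\alpha$, and the outer eccentricity is $\sqrt{1-c^2/\Lambda^2}+O(\de)$. No restriction is placed on the shape or the orientation of the inner orbit.

The \emph{label} of a state is the point $\xi=(L,\Lambda,c,w,p,\Omega)$ with
\begin{equation}\label{label}
L=\sqrt{a_1},\qquad w=|\be_1|^2-\tfrac52(\be_1\cdot\bn)^2,\qquad p=\frac{|\bC|-|\bG_2|}{\de\sqrt{a_1}},
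\end{equation}
where $\Omega\in\T:=\R/2\pi\mathbb Z$ is the longitude of $\be_1$ in the outer frame. One has $-\frac32\le w\le1$ and $\de p=\sqrt{1-|\be_1|^2}\cos\iota+O(\de)$.

\para{1B. Results and plan.}
In Section 2 we define an explicit set $\FF$ of labels by means of a pendulum in the variables $(p,\Omega)$. The main result, Proposition \ref{main}, applies to all data in a strip $|p|\le R$, apart from a set of probability $o(\de)$. If the label lies in $\FF$, the solution flips infinitely often and is an almost-collision motion. Otherwise it never flips, and $|r_1|$ is bounded away from zero.

In Section 3 we compute a constant $\gamma$, positive exactly when $m_0\neq m_1$, such that almost-collision has probability at least $\gamma\de+o(\de)$. The probability of a flip before the time $T\de^{-7}$, divided by $\de$, tends to $\gamma$ when $\de\to0$ and then $T\to\infty$. Section 4 contains some examples, and the computations are collected in Appendices A--C.

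We do not bound from above the probability of a flip on the whole time axis for data outside the strips $|p|\le R$. Nor do we compute how small $\de$ must be.

\section{Main results.}
\textbf{2A. Notations, and the pendulum.}
i) The symbol $O(\de^m)$ denotes a uniform bound. The symbol $\OO(\de^m)$ denotes $\de^m$ times a function (or map, or vector field) that is real analytic in the phase variables, in $c$ and in $\de$, including $\de=0$. Near a compact set, such a function extends holomorphically to a neighborhood independent of $\de$. For $x\in\R^3$ we write $x_\perp:=x_1+ix_2$.

ii) On the cylinder $(\eta,\psi)\in(-1,1)\times\T$ we define
\begin{equation}\label{coef}
\begin{gathered}
u:=\sqrt{1-\eta^2}\cos\psi,\qquad w:=u^2-\tfrac32\eta^2,\qquad a:=\frac{1+\eta^2}{1-\eta^2}\cos2\psi,\\
b:=\tfrac72w-1-\tfrac54\eta^2,\qquad d:=\tfrac5{16}\,u\,(1-8u^2+27\eta^2).
\end{gathered}
\end{equation}
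The \emph{Kozai flow} is $\eta'=\partial_\psi w$, $\psi'=-\partial_\eta w$. For $0<w<1$, a level of $w$ consists of two periodic orbits, around $(0,0)$ and $(0,\pi)$. For $-\frac32<w<0$, it consists of two periodic orbits winding around the cylinder. Let $\Pi(w)$ be their period, and let $A(w),B(w),D(w)$ be the time averages of $a,b,d$. For $w>0$ we use the orbit around $(0,0)$.

iii) The \emph{pendulum} attached to $(L,\Lambda,c,w)$ is the system $d\Omega/d\tau=\partial_p\EE$, $dp/d\tau=-\partial_\Omega\EE$, where
\begin{equation}\label{pend}
\begin{gathered}
\EE(p,\Omega):=\tfrac12A(w)\,p^2-\mu B(w)\,p-\ep D(w)\cos\Omega,\\
\mu:=\frac{\kappa L}{c},\qquad \ep:=\frac{\sigma L^2}{c^2}\sqrt{1-\frac{c^2}{\Lambda^2}} .
\end{gathered}
\end{equation}
We also put $\nu:=3m_2L^4/(4\Lambda^3c^3)$, and
\[
\FF:=\{\xi:\ 0<w<1,\ \text{$p$ takes both signs on the pendulum orbit of $\xi$}\}.
\]

iv) A label is \emph{regular} if the following conditions hold:
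\begin{itemize}
\item $w\notin\{-\frac32,0,1\}$, $A(w)\ne0$ and $\Pi'(w)\neq0$;
\item the value $\EE(p,\Omega)$ is not critical, and differs from $\pm\ep D(w)$;
\item the period of the pendulum orbit has nonzero derivative with respect to $\EE$.
\end{itemize}

\begin{lemma}\label{lpend}
i) Let $0<w<1$ and $u_*:=\sqrt{(3+2w)/5}$. Let $\eK,\eE$ be the complete elliptic integrals with squared modulus $(3-3w)/(3+2w)$. Then
\begin{equation}\label{ABD}
\begin{gathered}
\Pi=\frac{4\eK}{\sqrt{6+4w}},\qquad A=\frac{2\eE}{\eK}-1,\\
B=\frac{13}{3}w-1-\frac{(3+2w)\eE}{6\eK},\qquad D=\frac{5\pi u_*(4-11w)}{32\,\eK}.
\end{gathered}
\end{equation}
For $w<0$ one has $D=0$.

ii) The regular labels form an open set of full measure. The pendulum orbit of a regular label crosses $p=0$ transversally if $\xi\in\FF$, and does not meet $p=0$ otherwise.
\end{lemma}
\begin{proof}See Appendix A.\end{proof}

For $\mu=0$, Eqs.\ \eqref{pend} and \eqref{ABD} give the pendulum of \cite{KK}. The functions $\frac34A$ and $\frac34D$ are the averages computed in \cite{KDM}.

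\para{2B. A Lemma on reduction and regularization.}
We recall the Kustaanheimo--Stiefel construction \cite{SS,Zha}. Let $\MM$ be the set of nonzero $(z,v)\in\mathbb C^2\times\mathbb C^2$ with $\operatorname{Im}\bar z_1v_1=\operatorname{Im}\bar z_2v_2$, modulo the circle action that multiplies $(z_1,v_1)$ by $e^{i\phi}$ and $(z_2,v_2)$ by $e^{-i\phi}$. With the form $d\operatorname{Re}(\bar v\cdot dz)$, this is an analytic symplectic manifold. The relations
\[
x_\perp=2z_1z_2,\quad x_3=|z_1|^2-|z_2|^2,\quad v_1=2(y_\perp\bar z_2+y_3z_1),\quad v_2=2(y_\perp\bar z_1-y_3z_2)
\]
identify $\{z\ne0\}$ symplectically with $\{(x,y)\in\R^6:x\neq0\}$. The functions
\[
x,\quad |x|,\quad x\cdot y,\quad \bG:=x\times y,\quad Z:=\bG_3,\quad L:=\tfrac12|x|(|y|^2+1)
\]
are quadratic forms in $(z,v)$, so they are analytic on $\MM$. In particular $L=|v|^2/8+|z|^2/2$ has compact levels and a $2\pi$-periodic flow.

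Along this flow, $x$ describes a Kepler ellipse with semi-major axis $L$, and the eccentric anomaly grows at unit speed. Let $\be$ be the eccentricity vector of this ellipse, so that the mean of $x$ is $-L\be$, and let $\bj:=\bG/L$. Then $\be\cdot\bj=0$ and $|\be|^2+|\bj|^2=1$.

We need coordinates that are regular at collisions. For $|Y|+|Z|<L$, put $z_k=(z_k^++z_k^-)/2$ and $v_k=i(z_k^+-z_k^-)$, with
\begin{equation}\label{chart}
z_1^\pm=\sqrt{L-Y\pm Z}\;e^{\pm i(\lambda-\psi)/2},\qquad z_2^\pm=-\sqrt{L+Y\pm Z}\;e^{i\Omega\pm i(\lambda+\psi)/2}.
\end{equation}
Up to an exact form,
\[
\operatorname{Re}(\bar v\cdot dz)=\tfrac12\sum_{k,\pm}\pm|z_k^\pm|^2\,d\arg z_k^\pm=L\,d\lambda+Y\,d\psi+Z\,d\Omega .
\]
Thus \eqref{chart} gives canonical coordinates on a double cover of an open subset of $\MM$ of full measure. Adding $\pi$ to all three angles exchanges the two sheets. With $\eta:=Y/L$ and $\zeta:=Z/L$, averaging $x$ over $\lambda$ gives
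\begin{equation}\label{evec}
\be_3=\eta,\qquad \be_\perp=\tfrac12e^{i\Omega}\Big(\sqrt{1-(\eta+\zeta)^2}\,e^{i\psi}+\sqrt{1-(\eta-\zeta)^2}\,e^{-i\psi}\Big).
\end{equation}
Moreover,
\begin{equation}\label{coll}
x=0\qquad\text{when}\qquad(\lambda,\psi,Z)=(\pi,0,0).
\end{equation}

\begin{lemma}\label{lreg}
Add to $\MM$ two variables $(\Lambda,\ell)\in\R\times\T$, with the form $(\kappa\de)^{-1}d\Lambda\wedge d\ell$. For small $\de$, and for $(L,\Lambda,c)$ in a fixed neighborhood of $Q$, there is a Hamiltonian
\begin{equation}\label{ham}
\HH=h_1+\de^2h_2+\de^6f+\OO(\de^9),\qquad h_1=-\frac1{2L^2},\quad h_2=-\frac{\beta}{2\Lambda^2},\quad f=\OO(1),
\end{equation}
depending on the parameter $c$, with the following properties.

i) Modulo rotations, the states with $\bG_1\times\bG_2\neq0$ correspond one-to-one to points with $\bG_\perp\ne0$. Newtonian solutions correspond to orbits of $\HH$, whose time $s$ satisfies
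\begin{equation}\label{time}
\frac{dt}{ds}=\frac{|x|}{L+\OO(\de^6)},\qquad t=s+O(1+\de^6|s|).
\end{equation}
The Liouville measure is proportional to $(dt/ds)\,c\,dc$ times the symplectic volume.

ii) One has $|\bG_1|=|\bG|$, $|\bC|-|\bG_2|=Z$ and, in the outer frame,
\begin{equation}\label{phys}
\begin{gathered}
\sqrt{a_1}=L+O(\de^6),\qquad |r_1|=(L+O(\de^6))\,|x|,\\
\be_1=\be+O(\de),\qquad \cos\iota=\zeta/|\bj|+O(\de).
\end{gathered}
\end{equation}

iii) Let $\bar f$ be the mean of $f$ over the flows of $L$ and $\Lambda$. Up to $\OO(\de^2)$, it is invariant under the flow of $Z$. In the coordinates \eqref{chart}, with $\zeta=\de p$,
\begin{equation}\label{sec}
\bar f=\nu\Big[\tfrac16-w+\de^2\big(\tfrac12a\,p^2-\mu\,b\,p-\ep\,d\cos\Omega+q\big)\Big]+\OO(\de^3).
\end{equation}
Here $w,a,b,d$ are the functions \eqref{coef}, and $q$ is analytic and independent of $p,\Omega,\de$.
\end{lemma}
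\begin{proof}See Appendix B for i) and ii), and Appendix C for iii).\end{proof}

\noindent\textbf{Remarks.} i) The set $\bG_\perp=0$ consists of the horizontal ellipses and the rectilinear ones, and it contains all collisions. Both families have codimension two, so the orbits that meet them fill a null set. We discard these orbits from now on.

ii) By \eqref{evec} and \eqref{phys}, in a strip $|p|\le R$ the label \eqref{label} agrees with $(L,\Lambda,c,w(\eta,\psi),\zeta/\de,\Omega)$ up to $O(\de)$, locally uniformly on $\{\cos\psi>0\}$. For the first five entries, the restriction on $\psi$ is not needed. This justifies our use of the same letters.

The mean of $|x|/L$ over $\lambda$ is $1$, and the square $|\eta|+|\zeta|<1$ has area $2$. Hence, up to $O(\de^6)$, the variables $(\eta,\zeta,\psi,\Omega)$ have the constant density $1/(8\pi^2)$. Each level of $w$ has two components. By dominated convergence, every bounded set $\mathcal S$ of labels with null boundary satisfies
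\begin{equation}\label{meas}
\PP(\xi\in\mathcal S)=\de\,\mathfrak m(\mathcal S)+o(\de),\qquad d\mathfrak m:=d\mathfrak q\;\frac{\Pi(w)}{4\pi^2}\,dw\,dp\,d\Omega,
\end{equation}
where $\mathfrak q$ is the probability measure on $Q$ proportional to $L^2c\,dL\,d\Lambda\,dc$.

\para{2C. A Lemma on averaging over one angle.}
The four frequencies of the problem will be of orders $1$, $\de^3$, $\de^6$ and $\de^7$. We can therefore average over one angle at a time, with no small divisors. This device is classical; see \cite{JM,Fej,Zha}. The version below allows the Poisson bracket to be singular as $\de\to0$.

\begin{lemma}\label{lave}
Let a torus act on an analytic manifold, with generators $\partial_1,\partial_2,\dots$, preserving a symplectic form that depends on $\de$. Assume that, for some $n_0\in\{0,1\}$, the Hamiltonian field of every $\OO(1)$ function is $\OO(\de^{-n_0})$. Let $h$ be an invariant function with Hamiltonian field $\sum_j\omega_j\partial_j$, the $\omega_j$ being invariant. Consider
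\[
H=h+\de^mg+\OO(\de^N),\qquad g=\OO(1),\qquad\partial_jg=0\ \text{ for } j<k .
\]
Suppose that $\omega_k=\de^n\varpi$, with $\varpi$ and $1/\varpi$ both $\OO(1)$. Suppose also that, for an integer $l$ with $1\le l\le m-n-n_0$, one has $\omega_j=\OO(\de^{n+l})$ for all $j>k$.

Then, near any invariant compact set, there is a symplectic map $\Phi=\mathrm{id}+\OO(\de^l)$ such that
\[
H\circ\Phi=h+\de^m\big(\langle g\rangle_k+\de^lg'\big)+\OO(\de^N),\qquad g'=\OO(1),\quad\partial_jg'=0\ \text{ for } j\le k .
\]
Here $\langle\cdot\rangle_k$ is the mean over the $k$-th circle.
\end{lemma}
\begin{proof}
Define
\[
\chi:=\frac1{2\pi\varpi}\int_0^{2\pi}\theta\,\big(g-\langle g\rangle_k\big)\circ e^{\theta\partial_k}\,d\theta .
\]
An integration by parts gives $\varpi\,\partial_k\chi=g-\langle g\rangle_k$. Also, $\partial_j\chi=0$ for $j<k$.

For times in $[0,1]$, the flow of $\de^{m-n}\chi$ is $\mathrm{id}+\OO(\de^l)$. The derivative of $h$ along this flow is
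\[
-\de^{m-n}\sum_j\omega_j\partial_j\chi=-\de^m\big(g-\langle g\rangle_k\big)+\OO(\de^{m+l}).
\]
So the time-one map transforms $h+\de^mg$ into $h+\de^m\langle g\rangle_k+\de^{m+l}g_1$, where $g_1=\OO(1)$ and $\partial_jg_1=0$ for $j<k$.

We repeat the construction on the successive remainders $\de^{m+rl}g_r$, $r=1,2,\dots$ The corresponding map is $\mathrm{id}+\OO(\de^{(r+1)l})$, so it alters the terms already averaged only by $\OO(\de^{m+(r+1)l})$. Finitely many steps reach the order $N$.
\end{proof}

We apply the Lemma twice to \eqref{ham}, using the flows of $L$ and $\Lambda$. Here $n_0=0$, $\omega_1=L^{-3}$ and $\omega_2=\kappa\beta\de^3\Lambda^{-3}$. We take first $(k,m,n,l)=(1,6,0,3)$ and then $(2,6,3,3)$. After a symplectic map $\mathrm{id}+\OO(\de^3)$,
\begin{equation}\label{nf2}
\HH=h_1+\de^2h_2+\de^6\bar f+\de^9g+\OO(\de^N),
\end{equation}
where $g=\OO(1)$ is invariant under both flows. This holds wherever $(L,\Lambda,c)$ is near $Q$, even outside the chart \eqref{chart}.

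\para{2D. Two Lemmas on invariant tori.}
Let $\xi$ be a regular label. Choose a Kozai orbit on the level $w$, namely the one around $(0,0)$ if $w>0$. Its product with the pendulum orbit of $\xi$ and with the circles of $\lambda$ and $\ell$ is a four-dimensional torus in the space of the variables $(L,\lambda,\Lambda,\ell,\eta,\psi,p,\Omega)$. We call it a \emph{model torus}. All distances are measured in these variables.

\begin{lemma}\label{lnf}
Fix $N\ge10$. Near a model torus there are coordinates $(J,\theta)\in\R^4\times\T^4$, given by a map $\Theta_\de=\Theta_0+\OO(\de)$, with the following properties. The maps $\Theta_0(J,\cdot)$ parametrize model tori, with $\theta_3$ and $\theta_4$ the angle variables of the Kozai flow and of the pendulum. The symplectic form is
\begin{equation}\label{form}
dJ_1\wedge d\theta_1+(\kappa\de)^{-1}dJ_2\wedge d\theta_2+dJ_3\wedge d\theta_3+\de\,dJ_4\wedge d\theta_4 .
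\end{equation}
Finally, $\HH\circ\Theta_\de=h(J)+\OO(\de^N)$, where
\[
h=h_1+\de^2h_2+\de^6h_3+\de^8h_4+\OO(\de^9),\qquad h_k=h_k(J_1,\dots,J_k),\qquad \frac{\partial^2h_k}{\partial J_k^2}\neq0 .
\]
\end{lemma}
\begin{proof}
Put $J_1=L$, $J_2=\Lambda$ and $Z=\de P$, so that $P=Lp$. In the rescaled variables, the map leading to \eqref{nf2} is $\mathrm{id}+\OO(\de^2)$. The symplectic form now contains the term $\de\,dP\wedge d\Omega$, so we use Lemma \ref{lave} with $n_0=1$.

\step{Step 1. The Kozai angle.}
The function $h_3:=\nu(\frac16-w(Y/L,\psi))$ has one degree of freedom $(Y,\psi)$. Introduce its action-angle variables $(J_3,\theta_3)$ near the chosen orbit. Their generating function depends on $L$, so the change becomes symplectic after shifting $\lambda$ by a function of $(L,J_3,\theta_3)$. This shift affects only the last term of \eqref{nf2}.

Apply Lemma \ref{lave} with $h=h_1+\de^2h_2+\de^6h_3$ and $(k,m,n,l)=(3,8,6,1)$. By \eqref{sec}, the Hamiltonian becomes
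\[
h_1+\de^2h_2+\de^6h_3+\de^8\nu\big(\EE+\langle q\rangle_3\big)+\de^9g+\OO(\de^N),
\]
with a new $g$ independent of the first three angles. The term $\langle q\rangle_3$ does not involve $(P,\Omega)$.

\step{Step 2. The pendulum angle.}
Introduce action-angle variables $(J_4,\theta_4)$ for $h_4:=\nu(\EE+\langle q\rangle_3)$ and the form $dP\wedge d\Omega$, with $J_1,J_2,J_3$ as parameters. Their generating function enters with a factor $\de$. So the change becomes symplectic after shifting the first three angles by $\OO(\de)$ functions of $(J,\theta_4)$. Now include $\de^8h_4$ in $h$, and apply Lemma \ref{lave} with $(k,m,n,l)=(4,9,7,1)$.

The second derivatives of $h_1$ and $h_2$ do not vanish. For $h_3$ and $h_4$, this follows from the two conditions on the periods in the definition of a regular label.
\end{proof}

We shall use the KAM theorem of Biasco and Chierchia \cite[Theorem 1]{BC}. We state it for four degrees of freedom, after inserting the bound given there for the Lipschitz constant of the inverse frequency map.

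\medskip\noindent\textbf{KAM theorem.} \textsl{Let $U\subset\R^4$ be bounded, and equip $\R^4\times\T^4$ with the standard symplectic form. Let $h(I)$ and $g(I,\theta)$ be real analytic for $I$ in the complex $r$-neighborhood of $U$ and $|\operatorname{Im}\theta|<s_0\le1$. Put}
\[
\mathsf M:=\sup\|h''\|,\qquad \mathsf d:=\mathsf M^{-4}\inf_U|\det h''|,\qquad \epsilon:=\frac{\sup|g|}{\mathsf Mr^2}.
\]
\textsl{There is a constant $C$, depending only on $s_0$, such that the following holds if $\mathsf d>0$ and $C\epsilon\le\mathsf d^8$. Apart from a set of measure at most $C\max(r,\operatorname{diam}U)^4\,\mathsf d^{-9}\sqrt\epsilon$, the set $U\times\T^4$ is covered by invariant tori of $h+g$ that carry Diophantine linear flows. Each torus is a graph over $\T^4$, on which $I$ differs from a constant by at most $C\,\mathsf d^{-1}r\sqrt\epsilon$.}

\begin{lemma}\label{ltori}
Let $\mathcal K$ be a compact set of regular labels. Apart from a set of probability $O(\de^2)$, every state with label in $\mathcal K$ lies on an invariant torus of $\HH$ with Diophantine linear flow. This torus has the form
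\begin{equation}\label{torus}
\theta\mapsto\Theta_\de(J(\theta),\theta),\qquad J(\theta)\ \text{continuous},\qquad J(\theta)=J^0+O(\de).
\end{equation}
\end{lemma}
\begin{proof}
Cover the model tori of $\mathcal K$ by finitely many charts from Lemma \ref{lnf}, with $N=400$. Divide the four rows of $h''(J)$ by $1,\de^2,\de^6,\de^8$. As $\de\to0$, the result tends to a triangular matrix with diagonal entries $\partial^2h_k/\partial J_k^2$. Hence $|\det h''|$ is exactly of order $\de^{16}$.

The form \eqref{form} is standard in the actions $I=(J_1,J_2/(\kappa\de),J_3,\de J_4)$, and the Jacobian of $J\mapsto I$ is $1/\kappa$. In these actions $\mathsf M$ and $s_0$ are of order $1$, $\mathsf d$ is of order $\de^{16}$, and we can take $r$ of order $\de$. Moreover, $\operatorname{diam}U=O(\de^{-1})$ and $\epsilon=O(\de^{398})$.

So the KAM theorem applies for each $c$, with uniform constants, and the exceptional measure is $O(\de^{51})$. We integrate over $c$, and recall that the density $dt/ds$ of Lemma \ref{lreg} is bounded.
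\end{proof}

\para{2E. The main Proposition.}
For $0<w<1$ put
\[
\iota_*(w):=\arccos\sqrt{(3+2w)/5}\ <\ \arccos\sqrt{3/5}\ <\ \pi/4 .
\]

\begin{prop}\label{main}
Fix the masses, the box $Q$ and $R>0$. There are sets $\mathcal N_\de$ with $\PP(\mathcal N_\de)=o(\de)$ such that the following holds for every initial state outside $\mathcal N_\de$ whose label $\xi=(L,\Lambda,c,w,p,\Omega)$ has $|p|\le R$. The terms $o(1)$ tend to zero with $\de$, uniformly over these states.

i) The solution exists for all $t\in\R$, and $r_1,r_2$ are bounded. After reduction, regularization and a change of time, it is quasi-periodic with four frequencies. The first four entries of its label stay within $o(1)$ of their initial values.

ii) If $w>0$, the last two entries of the label at time $t$ differ by at most $o(1)(1+\de^7|t|)$ from the solution of the pendulum \eqref{pend} at time $\tau=\de^7\nu t/L$.

iii) If $\xi\in\FF$, then both for $t\to+\infty$ and for $t\to-\infty$,
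\begin{gather*}
\liminf\iota=\iota_*(w)+o(1),\qquad \limsup\iota=\pi-\iota_*(w)+o(1),\\
\liminf|\be_1|=\sqrt w+o(1),\qquad\limsup|\be_1|=1,\qquad \liminf|r_1|=0 .
\end{gather*}
So the solution flips infinitely often, and is an almost-collision motion.

iv) If $\xi\notin\FF$, the solution never flips, and $\inf_t|r_1|>0$.
\end{prop}
\begin{proof}
We first fix a compact set $\mathcal K$ of regular labels, and consider a solution on one of the tori \eqref{torus}. In Steps 1--4, the constants may depend on $\mathcal K$.

\step{Step 1. Proof of i) and ii).}
The orbit exists for all $s$ and avoids $\bG_\perp=0$. By Lemma \ref{lreg} i), it gives a Newtonian solution for all $t$. The torus is $O(\de)$-close to the model torus of $\xi$, and i) follows.

On the torus, Hamilton's equations give
\begin{equation}\label{freq}
\frac{d\theta_3}{ds}=\de^6\frac{\partial h_3}{\partial J_3}(J^0)+O(\de^7),\qquad \frac{d\theta_4}{ds}=\de^7\frac{\partial h_4}{\partial J_4}(J^0)+O(\de^8).
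\end{equation}
Since $P=Lp$, the derivative $\partial h_4/\partial J_4$ is $\nu/L$ times the frequency of the pendulum. Together with \eqref{time}, this proves ii), with $O(\de)$ in place of $o(1)$.

\step{Step 2. The inclination, for $\xi\in\FF$.}
From \eqref{evec} we get
\begin{equation}\label{e2}
|\be|^2=\eta^2+u^2-\tfrac12(1+a)\zeta^2+O(\zeta^4).
\end{equation}
In particular $|\be|^2-\frac52\eta^2=w+O(\de)$ along the solution.

We claim that $|\cos\iota|\le u_*+O(\de)$ at all times. If $|\bj|\ge\sqrt\de$, then $\zeta/|\bj|=O(\sqrt\de)$. If $|\bj|<\sqrt\de$, then $|\be|^2=1+O(\de)$, and so $|\be_\perp|^2=u_*^2+O(\de)$. Since $\bj\perp\be$, we have $|\zeta|/|\bj|\le|\be_\perp|/|\be|$. In both cases the claim follows from \eqref{phys}.

Next, consider an instant with $\psi=0$ and $p\neq0$. Then $1-\eta^2=u_*^2+O(\de)$, and \eqref{e2} gives $|\bj|^2=\zeta^2/(1-\eta^2)+O(\zeta^4)$. Therefore
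\begin{equation}\label{peak}
\cos\iota=u_*\operatorname{sgn}p+O(\de).
\end{equation}

Both $\psi$ and $\eta$ change sign along the Kozai orbit. By \eqref{freq}, each of them vanishes in every time interval of length $\mathrm{const}\cdot\de^{-6}$. On the other hand, in every period of the pendulum, $p$ stays positive on an interval of length of order $\de^{-7}$, and negative on another one. So \eqref{peak} occurs with both signs. This proves the assertions on $\iota$, and shows that
\begin{equation}\label{first}
\text{a flip occurs during } [0,T_{\mathcal K}\,\de^{-7}]
\end{equation}
for some constant $T_{\mathcal K}$. The zeros of $\eta$ give the lower limit of $|\be_1|$.

\step{Step 3. Almost-collision, for $\xi\in\FF$.}
The Kozai orbit crosses $\psi=0$ transversally, and the pendulum orbit crosses $p=0$ transversally. Hence the model torus has a point with $(\lambda,\psi,p)=(\pi,0,0)$, near which $\lambda,\psi,p,\ell$ are coordinates on it.

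Fix $\ell$, and take a small cube in $(\lambda,\psi,p)$ centered at this point, with size independent of $\de$. Using the common parameter $\theta$, map this cube into the torus \eqref{torus}. The map is continuous and moves points by $O(\de)$. So each of the functions $\lambda-\pi,\psi,p$, evaluated at the image, has opposite signs on the corresponding pair of faces. By the Poincar\'e--Miranda theorem, they have a common zero.

By \eqref{coll}, the invariant torus contains a point with $x=0$. Every half-orbit is dense in the torus, so $\liminf|r_1|=0$. Since $a_1(1-|\be_1|)\le|r_1|$, we also get $\limsup|\be_1|=1$.

\step{Step 4. Proof of iv).}
By Lemma \ref{lpend}, $p$ is bounded away from zero on the model torus, and hence on the invariant one. So $\zeta$ keeps its sign, and \eqref{phys} excludes a flip. Furthermore, $|r_1|\ge|\bG_1|^2/2\ge Z^2/2$.

\step{Step 5. Conclusion.}
Exhaust the regular labels with $|p|\le R$ by compact sets $\mathcal K_1\subset\mathcal K_2\subset\cdots$ with null boundaries. By \eqref{meas} and Lemma \ref{lpend},
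\[
\lim_{n\to\infty}\ \lim_{\de\to0}\ \de^{-1}\,\PP(|p|\le R,\ \xi\notin\mathcal K_n)=0 .
\]
It suffices to apply Lemma \ref{ltori} and Steps 1--4 to $\mathcal K_{n(\de)}$, where $n(\de)\to\infty$ slowly enough.
\end{proof}

\section{The probability of a flip.}
\textbf{3A. The measure of $\FF$.}
For fixed $(L,\Lambda,c,w)$ with $0<w<1$ and $A\ne0$, let $S$ be the area of the section of $\FF$ in the cylinder $(p,\Omega)$. Put
\[
p_*:=\frac{\mu B}{A},\qquad\Delta:=2\Big|\frac{\ep D}{A}\Big|^{1/2},\qquad \mathcal A(h):=\int_0^{2\pi}\Big(h-\Delta^2\sin^2\frac\Omega2\Big)_+^{1/2}d\Omega .
\]
Possibly after shifting $\Omega$ by $\pi$, the levels of $\EE$ are $(p-p_*)^2+\Delta^2\sin^2(\Omega/2)=h$. Such a level crosses $p=0$ when $p_*^2<h<p_*^2+\Delta^2$. It is connected if $h<\Delta^2$. If $h>\Delta^2$ it has two components, and only one of them can cross. Therefore
\[
S=\mathcal A(p_*^2+\Delta^2)-\mathcal A(p_*^2)+\big[\mathcal A(\Delta^2)-\mathcal A(p_*^2)\big]_+ ,
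\]
and, by \eqref{ABD} and \eqref{meas},
\begin{equation}\label{gamma}
\gamma:=\mathfrak m(\FF)=\frac1{\pi^2}\int_Qd\mathfrak q\int_0^1\frac{S\,\eK}{\sqrt{6+4w}}\,dw .
\end{equation}

This integral is finite. Indeed $S\le(2\pi+4)\Delta$, and $\eK$ has only a logarithmic singularity at $w=0$. The function $A$ increases from $-1$ to $1$ with positive derivative, so its only zero is simple. Since $S>0$ exactly when $\Delta>0$, we have $\gamma>0$ if and only if $m_0\ne m_1$.

\para{3B. An estimate for all initial data.}
Data far from the strip need a long time to reach it.

\begin{lemma}\label{ldrift}
Fix $T>0$ and let $\de$ be small. A solution that flips during $[0,T\de^{-7}]$ has initially $|p|\le C(1+T)$, where $C$ depends only on the masses and on $Q$.
\end{lemma}
\begin{proof}
Use the coordinates of \eqref{nf2}, with $N=10$. They differ from the original ones by $O(\de^3)$. The derivatives of $L$ and $\Lambda$ are $O(\de^{10})$, so the orbit stays in the domain for $|s|\le\de^{-8}$. By Lemma \ref{lreg} iii), $dZ/ds=O(\de^8)$. In view of \eqref{time}, the original $Z$ changes by $O(\de^3+T\de)$ during the given interval. By \eqref{phys}, a flip forces $Z$ to change sign.
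\end{proof}

\para{3C. The asymptotic probability.}

\begin{prop}\label{prob}
Let $\gamma$ be given by \eqref{gamma}.

i) The almost-collision motions that flip infinitely often, in both time directions, have probability at least $\gamma\de+o(\de)$.

ii) One has
\[
\lim_{T\to\infty}\ \limsup_{\de\to0}\ \Big|\,\de^{-1}\,\PP\big(\text{a flip occurs during }[0,T\de^{-7}]\big)-\gamma\,\Big|=0 .
\]
\end{prop}
\begin{proof}
Let $\mathcal K\subset\FF$ be a compact set of regular labels with null boundary. We can take $\mathfrak m(\mathcal K)$ as close to $\gamma$ as we wish. By \eqref{meas} and Proposition \ref{main}, the probability in i) is at least $\de\,\mathfrak m(\mathcal K)+o(\de)$. By Lemma \ref{ltori} and \eqref{first}, the same bound holds for the probability in ii) once $T\ge T_{\mathcal K}$.

For the upper bound in ii), apply Lemma \ref{ldrift}, and then Proposition \ref{main} iv) with $R=C(1+T)$. The probability is at most
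\[
\PP(\xi\in\FF,\ |p|\le R)+o(\de)\le\gamma\de+o(\de).\qedhere
\]
\end{proof}

\section{Examples.}
In the first two examples we assume $m_0\neq m_1$. Then $S>0$ for almost every $w\in(0,1)$, so every subinterval of $(0,1)$ contributes a probability of order $\de$ to case iii) of Proposition \ref{main}.

\para{Example 1: from almost circular orbits to almost-collision.}
Fix $e_0>0$ and take $w$ close to $0$. With probability at least $\mathrm{const}\cdot\de$, the inner eccentricity returns below $e_0$ infinitely often, while $\liminf|r_1|=0$. The extreme inclinations are close to $39.2^\circ$ and $140.8^\circ$.

\para{Example 2: complete reversals.}
Fix $\iota_0>0$ and take $w$ close to $1$. With probability at least $\mathrm{const}\cdot\de$, the inclination passes infinitely often from below $\iota_0$ to above $\pi-\iota_0$, and back. These are coplanar flips of the kind found in \cite{Li}.

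\para{Example 3: equal inner masses.}
If $m_0=m_1$, then $\ep=0$ and $\FF$ is empty. Within any strip $|p|\le R$, the solutions that ever flip, or that have $\inf|r_1|=0$, have probability $o(\de)$. For arbitrary masses, the same is true of the data with $w<0$. Thus the higher-order flips predicted for such data in \cite{Kle} do not contribute to $\gamma$.

\appendix
\section{Appendix. Proof of Lemma \ref{lpend}.}
\step{Step 1. The averages.}
With $u_1:=\sqrt{1-\eta^2}\sin\psi$, the Kozai flow reads
\[
u'=-3u_1\eta,\qquad u_1'=5u\eta,\qquad\eta'=-2uu_1 .
\]
For $0<w<1$ it is solved by
\[
u=u_*\operatorname{dn},\qquad u_1=\sqrt{1-w}\,\operatorname{sn},\qquad\eta=\sqrt{1-u_*^2}\,\operatorname{cn},
\]
where the argument is $\sqrt{6+4w}$ times the time and the squared modulus is $1-w/u_*^2$. This gives $\Pi$. The standard integrals of the powers of $\operatorname{dn}$ give
\[
\langle u\rangle=\frac{\pi u_*}{2\eK},\qquad\langle u^2\rangle=u_*^2\frac{\eE}{\eK},\qquad\langle u^3\rangle=\frac{u_*^2+w}{2}\langle u\rangle,\qquad\langle u^{-2}\rangle=\frac{\eE}{w\eK}.
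\]
Using $\eta^2=\frac23(u^2-w)$, we find
\[
a=\frac{2w}{u^2}-1+\Big(\frac{\eta\tan\psi}{1-\eta^2}\Big)',\quad b=\tfrac{13}3w-1-\tfrac56u^2,\quad d=\tfrac5{16}u(1-18w+10u^2).
\]
Averaging these identities proves \eqref{ABD}. For $w<0$, the shift $\psi\mapsto\psi+\pi$ preserves each orbit and the flow, and changes the sign of $d$. Hence $D=0$.

\step{Step 2. The regular labels.}
Openness is clear. The functions $\Pi$ and $A$ are analytic on $(-\frac32,0)$ and on $(0,1)$. As $w\to0$, the period diverges and the time averages concentrate at the saddles $(0,\pm\pi/2)$, where $a=-1$. So $\Pi'$ and $A$ have only isolated zeros in these intervals.

Now fix $(L,\Lambda,c,w)$ with $A\ne0$. On each family of periodic orbits of the pendulum, the period is analytic in $\EE$. It is not constant, because it diverges at the separatrix (or at the circle of equilibria, if $\ep D=0$). Thus only countably many levels of $\EE$ are excluded, and Fubini's theorem gives full measure.

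Finally, $\EE=-\ep D\cos\Omega$ on $p=0$. If the orbit of a regular label meets $p=0$, then $\ep D\sin\Omega\neq0$ at that point. So $w>0$ and the crossing is transversal.

\section{Appendix. Proof of Lemma \ref{lreg}, i) and ii).}
\step{Step 1. Reduction by rotations.}
Let $\mathbf k$ be the unit vector along $\bn\times\bG_1$. Let $\vartheta$ be the angle from $\mathbf k$ to $r_1$ about $\bG_1$, let $g$ be the angle from $\mathbf k$ to the outer pericenter about $\bn$, and let $\tilde\ell$ be the outer mean anomaly. By Jacobi's elimination of the nodes, in the form given by Deprit \cite{Dep}, the symplectic form is the differential of
\[
v_r\,d|r_1|+|\bG_1|\,d\vartheta+(\kappa\de)^{-1}\Lambda\,d\tilde\ell+|\bG_2|\,dg+|\bC|\,d\phi+C_z\,d\phi' .
\]
Here $v_r$ is the inner radial velocity. The variables $C_z\in(-|\bC|,|\bC|)$ and $\phi,\phi'\in\T$ fix the orientation of the system in space.

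Put $Z:=|\bC|-|\bG_2|$; the triangle inequality gives $|Z|<|\bG_1|$. In the outer frame, rotate $(r_1,\dot r_1)$ about $\mathbf k$ until its inclination becomes $\tilde\iota:=\arccos(Z/|\bG_1|)$. Call the result $(\tilde x,\tilde y)$, and let $\bG:=\tilde x\times\tilde y$, so that $\bG_3=Z$. Since $\mathbf k$ has longitude $-g$,
\[
\tilde y\cdot d\tilde x=v_r\,d|r_1|+|\bG_1|\,d\vartheta-Z\,dg .
\]
The one-form above is therefore
\[
\tilde y\cdot d\tilde x+(\kappa\de)^{-1}\Lambda\,d\tilde\ell+|\bC|\,d(\phi+g)+C_z\,d\phi' .
\]
So $(\tilde x,\tilde y,\Lambda,\tilde\ell)$ are symplectic coordinates for the reduced problem at fixed $c$. Integration over the orientation produces the weight $c\,dc$.

\step{Step 2. The reduced Hamiltonian is analytic in $\bG$.}
Let $\mathcal R$ be the inverse rotation, so that $r_1=\mathcal R\tilde x$. Put $\Gamma:=\kappa\de|\bG_2|=c-\kappa\de Z$. The law of cosines for $\bC=\bG_1+\bG_2$ gives
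\begin{equation}\label{cos}
\begin{gathered}
|\bG|\cos\iota=Z-\frac{\kappa\de}{2\Gamma}|\bG_\perp|^2,\\
\varsigma^2:=\frac{\sin^2\iota}{\sin^2\tilde\iota}=1+\frac{\kappa\de Z}{\Gamma}-\frac{\kappa^2\de^2}{4\Gamma^2}|\bG_\perp|^2 .
\end{gathered}
\end{equation}
The horizontal part of $\bG$ is $-|\bG|\sin\tilde\iota\;\bn\times\mathbf k$. Decomposing a vector $V\perp\bG$ along $\mathbf k$ and $\bG\times\mathbf k$, we obtain
\begin{equation}\label{rot}
(\mathcal RV)_\perp=V_\perp+\frac{\kappa\de}{2\Gamma}V_3\,\bG_\perp,\qquad(\mathcal RV)_3=\varsigma V_3 .
\end{equation}
The right-hand sides are analytic in $(V,\bG,c,\de)$, also at $\bG=0$. We use them to define $\mathcal RV$ for all $V$ and $\bG$.

The vector $X:=\de^2r_2$ is horizontal and is an analytic function of $(\Lambda,\Gamma,\tilde\ell)$. The reduced Hamiltonian is
\begin{gather*}
H=\frac{|\tilde y|^2}2-\frac1{|\tilde x|}-\frac{\beta\de^2}{2\Lambda^2}+\de^6F(\tilde x,\bG,\Lambda,\tilde\ell),\\
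\de^4F=\beta\Big(\frac1{|X|}-\frac{m_0}{|X+\de^2m_1r_1|}-\frac{m_1}{|X-\de^2m_0r_1|}\Big),\qquad r_1=\mathcal R\tilde x .
\end{gather*}
Let $P_n$ be the Legendre polynomials, evaluated at the cosine of the angle between $r_1$ and $X$. Then
\begin{equation}\label{leg}
F=-m_2\Big(\frac{|r_1|^2P_2}{|X|^3}+\sigma\de^2\frac{|r_1|^3P_3}{|X|^4}\Big)+\OO(\de^4),
\end{equation}
and $F$ is analytic also at $\tilde x=0$.

\step{Step 3. Regularization.}
Fix an energy $E$ and put $\varrho:=(-2E-\beta\de^2/\Lambda^2)^{1/2}$. As in \cite{Fej,Zha}, we rescale the inner variables and shift the outer anomaly:
\begin{equation}\label{scale}
\tilde x=\frac x\varrho,\qquad\tilde y=\varrho\,y,\qquad\tilde\ell=\ell-\frac{\kappa\beta\de^3}{\Lambda^3\varrho^2}\,x\cdot y .
\end{equation}
For fixed $E$, this map preserves $\bG$ and the form $y\cdot dx-(\kappa\de)^{-1}\ell\,d\Lambda$; so it is symplectic. Moreover,
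\[
|\tilde x|(H-E)=K:=\varrho L-1+\de^6\,\frac{|x|}{\varrho}\,F\Big(\frac x\varrho,\bG,\Lambda,\tilde\ell\Big).
\]
The function $K$ is analytic in $\varrho,\Lambda,\ell$ and on $\MM$. By the implicit function theorem, $K=0$ determines $\varrho$ as an analytic function of the other variables:
\[
\varrho=L^{-1}-\de^6|x|\,F(Lx,\bG,\Lambda,\ell)+\OO(\de^9).
\]
We define $\HH:=-\varrho^2/2-\beta\de^2/(2\Lambda^2)$. This has the form \eqref{ham}, with
\begin{equation}\label{f}
f=\frac{|x|}{L}\,F(Lx,\bG,\Lambda,\ell).
\end{equation}

With this function $\varrho$, the map \eqref{scale} is a diffeomorphism on $x\ne0$; its inverse is obtained by computing $\varrho$ from $E=H$. It sends each level $\HH=E$ to the level $H=E$, and preserves the restrictions of the symplectic forms. So it sends orbits to orbits.

\step{Step 4. Time, measure and elements.}
On the level $\HH=E$, the differential of $K$ at fixed $E$ equals both $|\tilde x|\,dH$ and $-\partial_EK\,d\HH$. Since $-\partial_EK=(L+\OO(\de^6))/\varrho$, we get the formula for $dt/ds$ in \eqref{time}.

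Locally, the symplectic volume is the product of the energy element, the time element and the symplectic volume of a transversal section of the level. Hence the Jacobian of \eqref{scale} is $dt/ds$.

Along the flow of $L$, the derivative of $x\cdot y$ is $L-|x|$. Therefore
\[
\frac d{ds}\big(t-s+L^2\,x\cdot y\big)=O(\de^6),
\]
which completes the proof of \eqref{time}.

Finally, $\varrho^2=1/a_1+O(\de^6)$ and $\varrho L=1+O(\de^6)$. One has
\[
\be=\frac{y\times\bG}{L}-\frac{x}{|x|},\qquad \be_1=\mathcal R\Big(\varrho\,y\times\bG-\frac x{|x|}\Big),\qquad |y\times\bG|\le2L .
\]
Together with \eqref{cos} and \eqref{rot}, these relations prove \eqref{phys}.

\section{Appendix. Proof of Lemma \ref{lreg}, iii).}
Along the flow of $L$, the vector $Lx$ describes an ellipse with semi-major axis $L^2$, and $\mathcal R$ is constant. The weight $|x|/L$ in \eqref{f} converts the eccentric anomaly into the mean anomaly. So $\bar f$ is the usual double average of \eqref{leg}, for the rotated ellipse. Steps 1 and 2 recall this classical computation.

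\step{Step 1. The outer average.}
Let $e_2=\sqrt{1-\Gamma^2/\Lambda^2}$, and let $\varphi$ be the outer true anomaly. Then $|X|^{-1}=(1+e_2\cos\varphi)/\Gamma^2$ and $d\ell=|X|^2d\varphi/(\Lambda^3\Gamma)$. For a fixed inner position $V$, it follows that
\[
\Big\langle\frac{|V|^2P_2}{|X|^3}\Big\rangle=\frac{|V|^2-3V_3^2}{4\Lambda^3\Gamma^3},\qquad
\Big\langle\frac{|V|^3P_3}{|X|^4}\Big\rangle=\frac{3e_2\,V_1(|V|^2-5V_3^2)}{8\Lambda^3\Gamma^5}.
\]

\step{Step 2. The inner average.}
Let $V$ run over an ellipse with unit semi-major axis and vectors $\be,\bj$. In its own plane, $V=(\cos\varphi'-|\be|,\,|\bj|\sin\varphi')$, with the weight $1-|\be|\cos\varphi'$. For any vector $W$, this gives
\begin{equation}\label{mom}
\begin{gathered}
\langle(W\cdot V)^2\rangle=\tfrac12\big[5(W\cdot\be)^2+|\bj\times W|^2\big],\\
\langle(W\cdot V)^3\rangle=-\tfrac58(W\cdot\be)\big[7(W\cdot\be)^2+3|\bj\times W|^2\big].
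\end{gathered}
\end{equation}

\step{Step 3. The quadrupole term.}
By Steps 1 and 2 and by \eqref{rot}, the first term of \eqref{leg} contributes
\begin{equation}\label{quad}
-\nu\,\frac{c^3}{\Gamma^3}\Big(|\be|^2-\tfrac52\varsigma^2\be_3^2+\tfrac12|\bj|^2\cos^2\iota-\tfrac16\Big)
\end{equation}
to $\bar f$. By \eqref{cos}, this is invariant under rotations about the third axis, that is, under the flow of $Z$. All other terms of $\bar f$ are $\OO(\de^2)$.

Now put $\zeta=\de p$. Up to $\OO(\de^3)$, Eqs.\ \eqref{evec} and \eqref{cos} give
\begin{gather*}
c^3/\Gamma^3=1+3\de^2\mu p,\qquad |\be|^2=\eta^2+u^2-\tfrac12\de^2(1+a)p^2,\\
\varsigma^2=1+\de^2\big(\mu p-\tfrac14\mu^2j_0^2\big),\qquad|\bj|\cos\iota=\de\big(p-\tfrac12\mu j_0^2\big),
\end{gather*}
where $j_0^2:=1-u^2-\eta^2=1-w-\frac52\eta^2$. So \eqref{quad} equals
\[
\nu\Big[\tfrac16-w+\de^2\Big(\tfrac12ap^2-\mu p\big(3w-\tfrac12-\tfrac52\eta^2-\tfrac12j_0^2\big)+q\Big)\Big]+\OO(\de^3),
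\]
with $q=-\frac18\mu^2j_0^2(j_0^2+5\eta^2)$. The factor multiplying $-\mu p$ is $b$.

\step{Step 4. The octupole term.}
This term already carries a factor $\de^2$, so we can evaluate its coefficient at $\de=\zeta=0$. The ellipse then lies in the vertical plane of longitude $\Omega$. In this plane, $\be$ has horizontal and vertical components $(u,\eta)$. Let $V_h$ be the horizontal component of $V$. Then $V_1(|V|^2-5V_3^2)=(V_h^3-4V_hV_3^2)\cos\Omega$. By \eqref{mom} and polarization,
\[
\langle V_h^3\rangle=-\tfrac58u(7u^2+3j_0^2),\qquad\langle V_hV_3^2\rangle=-\tfrac58u(7\eta^2+j_0^2).
\]
Hence $\langle V_h^3-4V_hV_3^2\rangle=\frac58u(1-8u^2+27\eta^2)=2d$. The second term of \eqref{leg} therefore contributes
\[
-\de^2\,\frac{3m_2\sigma e_2L^6}{4\Lambda^3c^5}\,d\cos\Omega+\OO(\de^3)=-\de^2\nu\,\ep\,d\cos\Omega+\OO(\de^3).
\]
Adding this to the result of Step 3 gives \eqref{sec}.

\end{document}
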